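\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\vecdisc}{vecdisc}
\DeclareMathOperator{\lcm}{lcm}

\title{Discrepancy of Homogeneous Arithmetic Progressions\\ with Bounded Differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A homogeneous arithmetic progression is a set of the form $\{d,2d,\ldots,kd\}$. Answering a question of Erd\H{o}s, Tao proved that every coloring of the positive integers by signs, or even by unit vectors, has unbounded discrepancy on these sets. We ask how much discrepancy is forced by the progressions of difference at most $N$. For unit vectors we show that the answer is $\sqrt{\log N}$, up to a power of $\log\log N$. For signs we show that it lies between $(\log N)^{1/2-o(1)}$ and $O(\log N)$. The earlier lower bound was a small power of $\log\log N$, and the earlier upper bounds were powers of $N$. Our lower bound holds inside every interval of length $8^N$. Its proof uses an arithmetic Kakeya set to reduce the problem to one about progressions in two-dimensional boxes. This gives a new proof of Tao's theorem, which needs no results on correlations of multiplicative functions.
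\end{abstract}

\section{Introduction}

Let $\mathcal{S}$ be a family of finite subsets of a set $\Omega$. For a function $f$ from $\Omega$ to a real Hilbert space, put
\[
\disc(\mathcal{S},f):=\sup_{S\in\mathcal{S}}\Big\|\sum_{n\in S}f(n)\Big\|.
\]
The \emph{discrepancy} $\disc(\mathcal{S})$ is the infimum of this quantity over all $f:\Omega\to\{-1,+1\}$. The \emph{vector discrepancy} $\vecdisc(\mathcal{S})$ is its infimum over all \emph{vector colorings}, that is, functions whose values are unit vectors. Clearly $\vecdisc(\mathcal{S})\le\disc(\mathcal{S})$. We write $A\lesssim B$, or $B\gtrsim A$, when $A\le CB$ for an absolute constant $C$, and we set $[n]:=\{1,\ldots,n\}$.

Arithmetic progressions are among the oldest examples in the subject. Roth~\cite{Roth} showed that every two-coloring of the integers has discrepancy $\gtrsim\sqrt{N}$ on some progression of difference at most $N$, and that the progressions inside $[X]$ have discrepancy $\gtrsim X^{1/4}$. The latter bound is tight, by work of Beck~\cite{Beck} and of Matou\v{s}ek and Spencer~\cite{MS}. Valk\'o~\cite{Valko} and Fox, Xu, and Zhou~\cite{FXZ} extended these results to boxes. Li and Nikolov~\cite{LN} sharpened the upper bound for boxes and extended both bounds to convex bodies. Their lower bound, like Roth's, is Fourier analytic, and averages over all translates of a progression.

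Such averaging is not available for \emph{homogeneous} progressions $\{d,2d,\ldots,kd\}$, which occupy just one residue class modulo each $d$. Erd\H{o}s~\cite{Erdos} asked if they have unbounded discrepancy. Tao~\cite{Tao} proved that they do, even for vector colorings. His proof combines a reduction to multiplicative functions due to Polymath~\cite{Polymath} with a logarithmically averaged case of Elliott's conjecture~\cite{TaoElliott}, which in turn relies on the Matom\"aki--Radziwi\l\l\ theorem~\cite{MR}.

The rate of growth is much less well understood. On $[X]$, the example of Borwein, Choi, and Coons~\cite{BCC} has discrepancy $O(\log X)$, and its vector-valued form has discrepancy $O(\sqrt{\log X})$. Erd\H{o}s conjectured that the first rate is optimal (see~\cite{Bloom}), and Tao~\cite{Tao} conjectured the same for the second. The only explicit lower bound we know of is due to McNamara~\cite{McNamara}, and it is no larger than $(\log\log X)^{1/484}$.

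We measure the growth in terms of the difference, as in the first of Roth's bounds. Let
\[
\HH_N:=\big\{\{d,2d,\ldots,kd\}: d\in[N],\ k\in\N\big\},
\]
a set system on $\N$. The examples just mentioned have infinite discrepancy even on $\HH_1$. General results on balancing vectors~\cite{BG} give $\disc(\HH_N)\lesssim N$, and we know of no earlier upper bound smaller than a power of $N$. Our main result replaces these bounds by powers of $\log N$ on both sides. For vector colorings the two powers agree.

\begin{theorem}[Homogeneous APs]\label{thm:main}
For every $N\ge16$,
\[
\frac{\sqrt{\log N}}{(\log\log N)^{3/2}}\lesssim\vecdisc(\HH_N)\lesssim\sqrt{\log N}
\qquad\text{and}\qquad
\frac{\sqrt{\log N}}{(\log\log N)^{3/2}}\lesssim\disc(\HH_N)\lesssim\log N.
\]
\end{theorem}

In other words, differences up to $\exp(D^{2+o(1)})$ are both necessary and sufficient to force vector discrepancy $D$.

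The lower bounds come from a statement that is uniform in the location. Call a set of consecutive multiples of $d$ a \emph{$d$-segment}. A $d$-segment in $\N$ is the difference of two nested homogeneous progressions, so the next theorem implies both lower bounds in Theorem~\ref{thm:main}.

\begin{theorem}[Homogeneous APs in Intervals]\label{thm:local}
Let $N\ge16$, let $I$ be any set of $8^N$ consecutive integers, and let $f$ be a vector coloring of $I$. There are a $d\le N$ and a $d$-segment $P\subseteq I$ with
\[
\Big\|\sum_{n\in P}f(n)\Big\|\gtrsim\frac{\sqrt{\log N}}{(\log\log N)^{3/2}}.
\]
\end{theorem}

As a by-product we improve McNamara's bound in its own setting.

\begin{corollary}\label{cor:finite}
For large $X$, the homogeneous progressions contained in $[X]$ have vector discrepancy $\gtrsim\sqrt{\log\log X}/(\log\log\log X)^{3/2}$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:local} with $N=\lfloor\log_8X\rfloor$ and $I=[8^N]$.
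\end{proof}

Theorem~\ref{thm:main} confirms Tao's predicted rate, up to a power of $\log\log N$, when $N$ bounds the difference. It does not settle his conjecture, or that of Erd\H{o}s, in the original form, where $N$ bounds the elements of the progression. It also leaves a quadratic gap for two-colorings. Our lower bounds depend on the Siegel--Walfisz theorem, so their constants are ineffective.

The proof of Theorem~\ref{thm:local} restores the averaging over translates. By the Chinese remainder theorem, progressions with distinct prime differences can all be made homogeneous by a single translation. So we may test one random progression for each prime difference. If all candidate progressions lie in a set that has far fewer points than there are primes, then a union bound shows that no coloring can be balanced on the sample without being balanced on average. An arithmetic Kakeya set has exactly this property. What remains is a problem of Roth's type in a box, with the directions restricted by a primality condition.

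Several of these ideas have precedents. The principle that the multiples of a prime behave like its other residue classes underlies Tao's entropy decrement argument~\cite{TaoElliott}, and the work of Helfgott and Radziwi\l\l~\cite{HR} and of Pilatte~\cite{Pilatte}. The Kakeya set we use is due to Green and Ruzsa~\cite{GR}, who also related such sets to multiples of primes in an interval. Averaging over smooth multipliers comes from Polymath~\cite{Polymath}, and our treatment of periodic functions is a variant of the generalized Borwein--Choi--Coons analysis in~\cite{Polymath,Tao}. As far as we know, Kakeya sets have not been used for this problem before.

\section{Background}

We collect here a Fourier estimate, three classical theorems on primes, and some combinatorial tools. The letter $p$ always denotes a prime.

\subsection{Fourier Analysis}

Let $\T:=\mathbb{R}/\Z$ and $e(\theta):=e^{2\pi i\theta}$, and let $\|\theta\|_\T$ be the distance from $\theta$ to the nearest integer. Hilbert spaces are complexified when we take Fourier transforms. For an integer $L\ge2$ and $\ell$ uniform in $[L]$, define
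\[
G(\theta):=\E_\ell\Big|\sum_{h=0}^{\ell-1}e(h\theta)\Big|^2 .
\]
If $F$ is a finitely supported function from $\Z^2$ to a Hilbert space and $v\in\Z^2$, then Parseval's identity gives
\begin{equation}\label{eq:parseval}
\E_\ell\sum_{z\in\Z^2}\Big\|\sum_{h=0}^{\ell-1}F(z+hv)\Big\|^2=\int_{\T^2}G(\ip{v,\xi})\,\|\widehat F(\xi)\|^2\,d\xi .
\end{equation}
The analogous identity holds on a finite cyclic group.

\begin{lemma}\label{lem:kernel}
$G(\theta)\gtrsim\min(L^2,\|\theta\|_\T^{-2})$.
\end{lemma}
\begin{proof}
If $\|\theta\|_\T\le1/L$, the inner sum has modulus at least $2\ell/\pi$ for every $\ell\le L/2$. Otherwise $|\E_\ell\cos2\pi\ell\theta|\le1/(2L\|\theta\|_\T)\le1/2$, and we use $G(\theta)=(1-\E_\ell\cos2\pi\ell\theta)/(2\sin^2\pi\theta)$.
\end{proof}

\subsection{Primes in Short Intervals}

\begin{theorem}\label{thm:primes}
There is an absolute constant $c_0\in(0,1/10)$ with the following property. For every $A>0$ there is a $B>0$ such that, for all sufficiently large $x$ and all $y$ with $x^{1-c_0}\le y\le x$, the following hold.
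\begin{enumerate}
\item[(P1)] If $q\le(\log x)^A$, $\gcd(u,q)=1$, and $0\le y'\le y$, then
\[
\sum_{\substack{x<p\le x+y'\\ p\equiv u\ (\mathrm{mod}\ q)}}\log p=\frac{y'}{\varphi(q)}+O_A\Big(\frac{y}{(\log x)^A}\Big).
\]
\item[(P2)] If $\big|\sum_{x<p\le x+y}e(p\beta)\log p\big|\ge y/(\log x)^A$, then $\|q\beta\|_\T\le(\log x)^B/y$ for some positive integer $q\le(\log x)^B$.
\item[(P3)] If $q\le x^{c_0}$ and $\gcd(u,q)=1$, then $(x,x+y]$ contains $\gtrsim y/(q^2\log x)$ primes congruent to $u$ modulo $q$.
\end{enumerate}
\end{theorem}

Part (P1) is the Siegel--Walfisz theorem in short intervals; see~\cite{PPS}. Part (P2) is the short interval form of Vinogradov's estimate, due to Zhan~\cite{Zhan}; see also~\cite{MSh}. Part (P3) is a quantitative form of Linnik's theorem. It follows from Gallagher's prime number theorem~\cite[Theorem 7]{Gallagher} and the classical fact that an exceptional zero modulo $q$ has distance $\gtrsim1/q$ from $1$.

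\subsection{Further Tools}

Grothendieck's inequality, with Krivine's constant~\cite{Krivine}, implies that for every real square matrix $M$ and all unit vectors $u_i$,
\begin{equation}\label{eq:groth}
\Big|\sum_{i,j}M_{ij}\ip{u_i,u_j}\Big|\le2\max_{\sigma,\tau}|\sigma^{\mathsf T}M\tau|,
\end{equation}
where $\sigma$ and $\tau$ range over sign vectors.

The following is a standard consequence of the fundamental lemma of sieve theory~\cite[Chapter 6]{FI}.

\begin{lemma}\label{lem:sieve}
There is an absolute integer $C_0$ such that, for $N\ge3$ and $\epsilon\in\{-1,+1\}$, any $N^{C_0}$ consecutive integers include one that is congruent to $\epsilon$ modulo $3$ and has no prime factor $p\le N$.
\end{lemma}

Our last tool is the Kakeya set of Green and Ruzsa. It contains an $H$-term progression of every difference in $[Q]$, and yet it can have far fewer than $Q$ elements.

\begin{lemma}[\cite{GR}]\label{lem:kakeya}
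Let $Q$ be the product of the first $\omega$ odd primes. For $a\in[Q]$, let $x_a\in[0,Q)$ be the residue of $a^2$ modulo $Q$. Then, for every $H\ge1$,
\[
\big|\{x_a+ta:a\in[Q],\ t\in[H]\}\big|\le H(H+1)\,Q\,(2/3)^\omega .
\]
\end{lemma}
\begin{proof}
Fix $t$. We have $4(x_a+ta)+t^2\equiv(2a+t)^2\pmod Q$. So $x_a+ta$ takes at most $(p+1)/2\le2p/3$ values modulo each $p\mid Q$, and at most $Q(2/3)^\omega$ values modulo $Q$. It also lies in $[(H+1)Q]$.
\end{proof}

\section{Discrepancy Upper Bound}

In this section we prove the two upper bounds in Theorem~\ref{thm:main}. We start from the Borwein--Choi--Coons coloring, in which each power of $3$ adds a bounded amount to the discrepancy. We keep its first $O(\log N)$ powers. The multiples of the next power are so sparse that we can cancel each of them, in all $N$ progressions, before the following one arrives. The difficulty is to keep the sums small while this cancellation is in progress.

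\subsection{A Walk on Divisors}

For $k\in[N]$, let $\one_k\in\{0,1\}^N$ be the indicator vector of the divisors of $k$.

\begin{lemma}\label{lem:walk}
For every $\rho\in\{0,1\}^N$ there is a sequence of at most $N^3$ vectors, each of the form $\pm\one_k$, whose sum is $-\rho$ and whose partial sums all have $\ell_\infty$ norm at most $2+\log_2N$.
\end{lemma}
\begin{proof}
We construct, by induction on $k$, a sequence of length at most $k^2$ whose sum is the $k$-th standard basis vector and whose partial sums have norm at most $1+\log_2k$. It consists of $\one_k$, followed by the negated sequence of each proper divisor of $k$ in turn. For $k\ge2$ its length is at most $1+\sum_{j\ge2}k^2/j^2\le k^2$. Every partial sum is a zero-one vector minus a partial sum for some $k'\le k/2$, so the norm bound holds too.

The lemma follows by concatenating the negated sequences of all $k$ with $\rho_k=1$.
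\end{proof}

\subsection{The Colorings}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
Let $\chi$ be the non-principal character modulo $3$, and write $n=3^{v(n)}n^*$ with $3\nmid n^*$. Call $n$ a \emph{$k$-pivot} if $n=kr$, where $k\le N$ and $r$ has no prime factor $p\le N$. Its \emph{sign} is $\chi(n^*)$. A number $d\le N$ divides a $k$-pivot exactly when it divides $k$. By Lemma~\ref{lem:sieve}, any $T:=N^{C_0+1}$ consecutive positive integers include $k$-pivots of both signs.

Put $\lambda:=\lceil2+\log_2N\rceil$, and let $A$ be the least integer with $3^A>2\lambda N^3T$. Then $A\lesssim\log N$, and no pivot is divisible by $3^A$. We define $f=f_0+g$, where $f_0$ vanishes on the multiples of $3^A$ and $g$ is a correction. The correction is zero except where specified, and we choose it one block $[i3^A,(i+1)3^A)$ at a time, for $i=1,2,\ldots$. While doing so we track the running sums
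\[
\sigma_d(x):=\sum_{n\le x,\ d\mid n}g(n),\qquad d\in[N].
\]

\emph{Signs.} Let $f_0(n):=\chi(n^*)$ when $v(n)<A$. In any homogeneous progression, the terms with a fixed value of $v(n)$ sum to $0$ or $\pm1$. So $\disc(\HH_N,f_0)\le A$.

We maintain $\sigma\in\{0,1\}^N$ at the end of every block. At the first point of a block set $g=1$. Now $\sigma\in\{0,1,2\}^N$. Let $\rho$ be the indicator vector of the coordinates equal to $2$, and take the sequence given by Lemma~\ref{lem:walk}. For each of its terms $\epsilon\one_k$ in turn, move to the next $k$-pivot $n$ of sign $-\epsilon$ and set $g(n):=2\epsilon$. This makes $f(n)=\epsilon$ and adds $2\epsilon\one_k$ to $\sigma$.

The process ends inside the block, and it restores $\sigma\in\{0,1\}^N$. At all times $\|\sigma\|_\infty\le2+2\lambda$. Hence $f$ is a two-coloring with $\disc(\HH_N,f)\le A+2+2\lambda\lesssim\log N$.

\emph{Vectors.} Let $\mathbf e_0,\ldots,\mathbf e_{A-1},\mathbf e_*$ be orthonormal, and let $f_0(n):=\chi(n^*)\mathbf e_{v(n)}$ when $v(n)<A$. Then $\disc(\HH_N,f_0)\le\sqrt A$.

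This time we maintain $\sigma=0$ at the end of every block. At the first point of a block set $g=\mathbf e_*$, so that $\sigma=\rho\,\mathbf e_*$ for a zero-one vector $\rho$. Run through the sequence of Lemma~\ref{lem:walk} $\lambda$ times. For each term $\epsilon\one_k$, move to the next $k$-pivot of sign $+1$, and then to the next one of sign $-1$. At both of them set
\[
f(n):=\sqrt{1-\delta^2}\,f_0(n)+\epsilon\delta\,\mathbf e_*,\qquad\delta:=\frac1{2\lambda}.
\]
These are unit vectors. The two values of $f_0$ are opposite, so the pair adds exactly $(\epsilon/\lambda)\one_k\,\mathbf e_*$ to $\sigma$. Each individual correction has norm at most $2\delta\le1$.

The process again ends inside the block, now with $\sigma=0$. At all times $\|\sigma_d\|\le3$ for every $d$. Hence $\disc(\HH_N,f)\le\sqrt A+3\lesssim\sqrt{\log N}$.
\end{proof}

\section{Discrepancy Lower Bound}

We turn to Theorem~\ref{thm:local}. Suppose that $f$ has small sums on all segments. Section~\ref{sec:periodic} treats the model case of a periodic function. Such a function can have small sums on all segments only if it nearly vanishes on the multiples of a typical smooth number, as a Dirichlet character does. Section~\ref{sec:boxes} finds a family of boxes in which $f$ has small sums, on average, on \emph{all} translates of progressions with prime differences. Section~\ref{sec:directions} shows that only frequencies close to rationals of small order can avoid these progressions. Finally, Section~\ref{sec:end} concludes that $f$ is locally almost periodic, and applies the model case.

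\subsection{Periodic Functions}\label{sec:periodic}

Fix an integer $R\ge2$. Let $g:=\lceil\log_2(100R)\rceil$, and let $k_p:=\lceil R/p\rceil$ for $p\le R$. Define a random integer $s:=\prod_{p\le R}p^{v_p}$, where the exponents are independent and
\[
\Pr[v_p=v]\ \propto\ 2^{-|\lfloor v/k_p\rfloor-g|}\qquad\text{for }0\le v<(2g+1)k_p .
\]
Call $s$ \emph{interior} if $v_p\ge k_p$ for all $p\le R$. A union bound shows that $s$ is interior with probability at least $1-R2^{-g}\ge0.99$. Moreover, if $s_0$ is an interior value of $s$ and $0\le i<k_p$, then
\begin{equation}\label{eq:shift}
\Pr[s=s_0]\le2\Pr[s=s_0/p^i].
\end{equation}
Set
\[
W:=\lcm(1,\ldots,R)\prod_{p\le R}p^{(2g+1)k_p}.
\]
Then $s\cdot\lcm(1,\ldots,R)$ always divides $W$. By the estimates of Chebyshev and Mertens,
\begin{equation}\label{eq:W}
\log W\lesssim R\log^2R .
\end{equation}

\begin{lemma}\label{lem:periodic}
Let $L\ge W$, and let $\Phi$ map $\Z/W\Z$ to the unit ball of a Hilbert space. Choose $s$ as above. Given $s$, choose independently a uniform multiple $j$ of $s$ in $\Z/W\Z$, a uniform unit $u$ modulo $W$, and a uniform $\ell\in[L]$. Then, for an absolute constant $C$,
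\[
\E\|\Phi(j)\|^2\le\frac1{100}+\frac{C\Delta}{R},\qquad\text{where}\quad\Delta:=\E\Big\|\sum_{h=0}^{\ell-1}\Phi(j+hsu)\Big\|^2 .
\]
\end{lemma}
\begin{proof}
Expand $\Phi(sy)=\sum_\theta c_s(\theta)e(\theta y)$, where $\theta$ ranges over the subgroup of $\T$ of order $W/s$. Let $w_s(q)$ be the sum of $\|c_s(\theta)\|^2$ over the $\theta$ of order exactly $q$. By Parseval's identity,
\[
\E\|\Phi(j)\|^2=\E_s\sum_qw_s(q),\qquad\Delta=\E_s\sum_\theta\|c_s(\theta)\|^2\,\E_uG(u\theta).
\]
If $\theta$ has order $q\ge2$, then $u\theta=1/q$ with probability $1/\varphi(q)$. So $\E_uG(u\theta)\gtrsim q$ by Lemma~\ref{lem:kernel}. Also $G(0)\gtrsim L^2\ge R$. Writing $E(q):=q\,\E_sw_s(q)$, we obtain
\begin{equation}\label{eq:energy}
R\,E(1)+\sum_{q\ge2}E(q)\lesssim\Delta .
\end{equation}
Thus $q=1$ and all $q>R$ together contribute $O(\Delta/R)$ to $\E\|\Phi(j)\|^2$. The values of $s$ that are not interior contribute at most $1/100$.

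It remains to treat $2\le q\le R$ and interior $s$. Let $p$ be the least prime factor of $q$, and let $0\le i<k_p$. Comparing the two expansions gives
\[
c_s(\theta)=\sum_{\theta':\ p^i\theta'=\theta}c_{s/p^i}(\theta').
\]
Suppose that $\theta$ has order $q$. Since $p\mid q$, each of the $p^i$ frequencies $\theta'$ has order exactly $qp^i$. The Cauchy--Schwarz inequality therefore gives $w_s(q)\le p^iw_{s/p^i}(qp^i)$. We apply \eqref{eq:shift} and average over $i$, to get
\[
\E_s\big[w_s(q)\,\one\{s\text{ interior}\}\big]\le\frac{2}{k_p\,q}\sum_{i=0}^{k_p-1}E(qp^i).
\]
Now sum over $q$. A given term $E(q')$ arises only when $p$ is the least prime factor of $q'$ and $q=q'/p^i$ is a multiple of $p$. Its total coefficient is at most
\[
\frac2{k_p}\Big(\frac1p+\frac1{p^2}+\cdots\Big)\le\frac4{pk_p}\le\frac4R .
\]
By \eqref{eq:energy}, the sum is $O(\Delta/R)$.
\end{proof}

\subsection{From Homogeneous Progressions to Boxes}\label{sec:boxes}

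From now on $N$, $I$, and $f$ are as in Theorem~\ref{thm:local}. Let $D\ge1$ be the largest norm of the sum of $f$ over a $d$-segment in $I$ with $d\le N$.

The next lemma is the main new step. Its progressions are not required to be homogeneous with respect to the prime $d$.

\begin{lemma}\label{lem:transfer}
Let $W\le N$ and $L$ be positive integers, and let $X\subseteq[N]$ be nonempty. Let $(d,s,P)$ be a random triple in which
\begin{itemize}
\item $d$ is a prime not dividing $W$, $s$ is a divisor of $W$, and $sd\le N$;
\item $P\subseteq X$ is a possibly empty progression of difference $sd$, with at most $L$ terms, all of them divisible by $s$.
\end{itemize}
Suppose that $\Pr[d=p]\le1/(24L^4|X|)$ for every $p$. Then there is an integer $n_0$ such that $n_0+X\subseteq I$ and
\[
\E\Big\|\sum_{n\in P}f(n_0+n)\Big\|^2\le D^2+1 .
\]
\end{lemma}
\begin{proof}
Let $\pi_p:=\Pr[d=p]$. Independently for each $p$ with $\pi_p>0$, sample $(s_p,P_p)$ from the law of $(s,P)$ conditioned on $d=p$. Consider the $X\times X$ matrix
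\[
M:=\sum_p\pi_p\one_{P_p}\one_{P_p}^{\mathsf T},
\]
whose mean is $\overline M:=\E\,\one_P\one_P^{\mathsf T}$. For fixed $\sigma,\tau\in\{-1,+1\}^X$, the quantity $\sigma^{\mathsf T}M\tau$ is a sum of independent terms bounded by $\pi_pL^2$. Hoeffding's inequality gives
\[
\Pr\big[|\sigma^{\mathsf T}(M-\overline M)\tau|\ge\tfrac12\big]\le2\exp\Big(-\frac1{8L^4\max_p\pi_p}\Big)\le2e^{-3|X|}<4^{-|X|}.
\]
So we can fix a sample for which $|\sigma^{\mathsf T}(M-\overline M)\tau|<1/2$ for all $\sigma$ and $\tau$.

We require that $W$ divide $n_0$, and that $p$ divide the elements of $n_0+P_p$ for every $p$. By the Chinese remainder theorem, these conditions hold on a residue class whose modulus is at most $W\prod_{p\le N}p\le N4^N$. Since $N4^N+N\le8^N$, this class contains an $n_0$ with $n_0+X\subseteq I$.

Each $n_0+P_p$ is now an $(s_pp)$-segment. With $u_n:=f(n_0+n)$, this gives $\sum_{n,n'}M_{nn'}\ip{u_n,u_{n'}}\le D^2$. By \eqref{eq:groth}, replacing $M$ by $\overline M$ changes the left side by at most $1$.
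\end{proof}

\paragraph{Parameters.} We choose a large absolute constant $C_1$, then a small absolute constant $c_1$, and we take $N$ large in terms of both. This is enough, since the theorem is trivial for bounded $N$. Assume for contradiction that
\begin{equation}\label{eq:assume}
D^2\le\frac{c_1\log N}{(\log\log N)^3}.
\end{equation}
Let $R:=\lceil C_1D^2\rceil\le\log N$, and define $s$ and $W$ as in Section~\ref{sec:periodic}. In Lemma~\ref{lem:kakeya}, take the largest $\omega$ for which $Q\le N^{c_0/4}$. Then $\omega$ has order $\log N/\log\log N$. If $c_1$ is small enough, \eqref{eq:W} and \eqref{eq:assume} give $W\le(3/2)^{\omega/40}$.

Let $L$ be the largest multiple of $W$ that is at most $(3/2)^{\omega/40}$. Thus $L=N^{o(1)}$, but $L$ exceeds every fixed power of $\log N$. Put
\[
Y:=\lfloor\sqrt N\rfloor,\qquad H:=L^{11},\qquad K:=HY,\qquad\Omega:=[H]\times[K].
\]
Both $H$ and $K$ are multiples of $W$. For $a\in[Q]$, map the box $\Omega$ into the integers by
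\[
n_a(t,j):=K(x_a+ta)+j .
\]
Let $X:=\bigcup_an_a(\Omega)$. Then $X\subseteq[N]$, and Lemma~\ref{lem:kakeya} gives
\begin{equation}\label{eq:X}
|X|\le2L^{33}\,YQ\,(2/3)^\omega .
\end{equation}

\paragraph{Directions.} Under $n_a$, a step in the direction $b=(m,r)$ becomes a step of size $d=Kam+r$. For each $a$ we define three distributions on directions for which $d$ is prime. In each case we specify $m$ and $d$, which determine $r$.
\begin{itemize}
\item[$\DD_1$:] Choose $m$ uniformly in $[L^8]$. Choose a prime $d\in(Kam,Kam+L^8Y]$ with probability proportional to $\log d$.
\item[$\DD_2$:] Choose $m$ uniformly in $[L]$. Choose a prime $d\in(Kam,Kam+LY]$ with probability proportional to $\log d$.
\item[$\DD_3$:] Choose $m$ uniformly in $[L]$, and choose a uniform unit $u$ modulo $W$. Choose $d$ uniformly among the primes in $(Kam,Kam+LY]$ that are congruent to $u$ modulo $W$.
\end{itemize}
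Each of these intervals $(x,x+y]$ satisfies $\sqrt N\le x\le N^{1/2+c_0/4+o(1)}$ and $Y\le y\le x$. So Theorem~\ref{thm:primes} applies to it. In particular $\DD_3$ is well defined by (P3). Under $\DD_3$, the direction $b$ modulo $W$ is uniform on $(\Z/W\Z)\times(\Z/W\Z)^\times$.

Let $\Lambda_s:=\Z\times s\Z$. From here on, $a$ is uniform in $[Q]$, $\ell$ is uniform in $[L]$, and $a$, $\ell$, $s$ are independent.

\begin{lemma}\label{lem:boxes}
There are functions $F_a$ on $\Z^2$, for $a\in[Q]$, which take unit vector values on $\Omega$ and vanish elsewhere, such that for $i=1,2,3$,
\begin{equation}\label{eq:boxes}
\E_{a,s,\ell}\ \E_{b\sim\DD_i}\ \frac{s}{|\Omega|}\sum_{z\in\Lambda_s}\Big\|\sum_{h=0}^{\ell-1}F_a(z+hsb)\Big\|^2\le24D^2 .
\end{equation}
\end{lemma}
\begin{proof}
Choose $i$ uniformly in $[3]$, and then $b\sim\DD_i$. Choose $z$ uniformly among the $4|\Omega|/s$ points of $\Lambda_s$ in $(-H,H]\times(-K,K]$. Let
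\[
P:=n_a\big(\{z+hsb:0\le h<\ell\}\cap\Omega\big).
\]
This is a progression of difference $sd\le N$, and its terms are divisible by $s$. Also $d>K>R$, so $d\nmid W$.

Given $i$, $a$, and $m$, each prime is chosen with probability $O(L^2/Y)$, by (P1) and (P3). Since $1\le r\le K$, the pair $(d,m)$ determines $a$. Therefore $\Pr[d=p]\lesssim L^2/(QY)$ for every $p$. By \eqref{eq:X},
\[
L^4|X|\max_p\Pr[d=p]\lesssim L^{39}(2/3)^\omega=o(1).
\]
So Lemma~\ref{lem:transfer} applies. Set $F_a(z):=f(n_0+n_a(z))$ for $z\in\Omega$.

The coordinates of $hsb$ are nonnegative, and at most $L^{10}\le H$ and $L^{10}Y\le K$ respectively. Hence every $z$ that contributes to \eqref{eq:boxes} lies in the range we sampled from. The left side of \eqref{eq:boxes} is therefore at most $3\cdot4\cdot(D^2+1)\le24D^2$.
\end{proof}

\subsection{Progressions with Prime Differences in a Box}\label{sec:directions}

For a constant $B$, say that $(\alpha,\beta)\in\T^2$ is \emph{$B$-close} to $(\alpha_0,\beta_0)$ if
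\[
\|\alpha-\alpha_0\|_\T\le\frac{(\log N)^B}{L^8}\qquad\text{and}\qquad\|\beta-\beta_0\|_\T\le\frac{(\log N)^B}{L^8Y}.
\]

\begin{lemma}\label{lem:directions}
There is an absolute constant $B$ such that the following holds for every $a\in[Q]$. If $\xi\in\T^2$ is not $B$-close to any point of order at most $R$, then
\[
\E_{b\sim\DD_1}G(\ip{b,\xi})+\E_{b\sim\DD_2}G(\ip{b,\xi})\gtrsim R .
\]
\end{lemma}
\begin{proof}
Write $\xi=(\alpha,\beta)$, and first let $b\sim\DD_1$. By Lemma~\ref{lem:kernel}, $G(\theta)\gtrsim|\sum_{h=0}^{R-1}e(h\theta)|^2$. Expanding the square gives
\[
\E\Big|\sum_{h=0}^{R-1}e(h\ip{b,\xi})\Big|^2\ge R-R^2\max_{1\le h<R}\big|\E\,e(h\ip{b,\xi})\big| .
\]
So we are done unless there is an $h$ with $1\le h<R$ and
\begin{equation}\label{eq:large}
\big|\E_m\,e(hm\alpha)\,\Gamma_m\big|\ge\frac1{2R}\ge\frac1{2\log N},\qquad\text{where }\Gamma_m:=\E[e(hr\beta)\mid m].
\end{equation}

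Let $y:=L^8Y$. Some $|\Gamma_m|$ is at least $1/(2\log N)$. By (P2), we can write $h\beta=a_1/q_1+\eta$ in $\T$, with $\gcd(a_1,q_1)=1$, $q_1\le(\log N)^{O(1)}$, and $|\eta|\le(\log N)^{O(1)}/y$. Recall that $r=d-Kam$. By partial summation and (P1), with $A$ a large absolute constant, every $m$ satisfies
\[
\Gamma_m=e\Big(-\frac{a_1Kam}{q_1}\Big)\cdot\frac{\mu(q_1)}{\varphi(q_1)}\cdot\frac1y\int_0^ye(\eta t)\,dt+O\big((\log N)^{-2}\big).
\]
Only the first factor of the main term depends on $m$, and the other two have modulus at most $1$. Summing the geometric series in \eqref{eq:large} therefore gives
\[
\|h\alpha-a_1Ka/q_1\|_\T\lesssim\frac{\log N}{L^8}.
\]
It follows that $\xi$ is $B$-close, for an absolute constant $B$, to a point $\xi_0$ whose order $q$ divides $hq_1$. Thus $q\le(\log N)^{O(1)}$, and by hypothesis $q>R$.

Now let $b\sim\DD_2$. These directions are shorter, so $\ip{b,\xi}=\ip{b,\xi_0}+o(1/q)$. The change of variables from $(m,r)$ to $(m,d)$ is unimodular. Hence $\ip{b,\xi_0}=(u_1m+u_2d)/q$ for some integers with $\gcd(u_1,u_2,q)=1$. By (P1), the pair $(m,d)$ modulo $q$ takes each value in $(\Z/q\Z)\times(\Z/q\Z)^\times$ with probability $(1+o(1))/(q\varphi(q))$.

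Under the uniform distribution on this set, $u_1m+u_2d\equiv1\pmod q$ with probability at least $1/q$. By the Chinese remainder theorem, it is enough to check this for a prime power $q=p^k$. If $p\nmid u_1$, then each $d$ gives exactly one solution $m$. If $p\mid u_1$, then $p\nmid u_2$, and each $m$ gives exactly one solution $d$, which is a unit.

Thus $\|\ip{b,\xi}\|_\T\le2/q$ with probability $\gtrsim1/q$. Lemma~\ref{lem:kernel} gives $\E_{b\sim\DD_2}G(\ip{b,\xi})\gtrsim q>R$.
\end{proof}

\subsection{Reduction to the Periodic Case}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We keep assumption \eqref{eq:assume} and the functions $F_a$ of Lemma~\ref{lem:boxes}. Let $\kappa$ be the uniform probability measure on $W\cdot([L^6]\times[L^6Y])$, and let $\widetilde F_a:=F_a*\kappa$. This function is supported in $\Omega':=[0,2H)\times[0,2K)$.

The measure $\kappa$ lives on $W\Z^2\subseteq\Lambda_s$. So convolution with $\kappa$ commutes with restriction to $\Lambda_s$, and by Jensen's inequality \eqref{eq:boxes} remains true with $\widetilde F_a$ in place of $F_a$. The smoothed function is also almost periodic. If $v\in W\Z^2$ has $|v_1|\le2L^3$ and $|v_2|\le2L^3Y$, then
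\begin{equation}\label{eq:almost}
\|\widetilde F_a(z+v)-\widetilde F_a(z)\|\lesssim L^{-3}\qquad\text{for all }z.
\end{equation}

\emph{Step 1: smoothing preserves most of the mass.} By Parseval's identity,
\[
d\nu_{a,s}(\xi):=\frac s{|\Omega|}\,\big\|\widehat{F_a\one_{\Lambda_s}}(\xi)\big\|^2\,d\xi
\]
is a probability measure on $\T^2$. By \eqref{eq:parseval}, inequality \eqref{eq:boxes} says that
\[
\E_{a,s}\int_{\T^2}\E_{b\sim\DD_i}G(\ip{b,s\xi})\,d\nu_{a,s}(\xi)\le24D^2 .
\]
Choose $a$ and $s$ at random, and then $\xi\sim\nu_{a,s}$. By Lemma~\ref{lem:directions} and Markov's inequality, $s\xi$ is $B$-close to a point of order at most $R$, except with probability $O(D^2/R)$. This probability is at most $1/10$ when $C_1$ is large.

Outside the exceptional event, $\xi$ itself is $B$-close to a point whose order divides $s\cdot\lcm(1,\ldots,R)$, and hence divides $W$. The support of $\kappa$ lies in $W\Z^2\cap([L^7]\times[L^7Y])$, so $\widehat\kappa(\xi)=1+o(1)$. Therefore
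\begin{equation}\label{eq:mass}
\E_{a,s}\ \frac s{|\Omega|}\sum_{z\in\Lambda_s}\|\widetilde F_a(z)\|^2=\E_{a,s}\int_{\T^2}|\widehat\kappa|^2\,d\nu_{a,s}\ge\frac45 .
\end{equation}

\emph{Step 2: a periodic function.} For $z\in(\Z/W\Z)^2$, let $[z]$ be its representative in $\{0,\ldots,W-1\}^2$. We define a function $\Phi$ on $\Z/W\Z$, with values in an orthogonal direct sum of copies of our Hilbert space. The summands are indexed by $a\in[Q]$, $w\in W\Z^2\cap\Omega'$, and $t,c\in\Z/W\Z$. The corresponding component of $\Phi$ is
\[
\Phi_{a,w,t,c}(j):=\frac1{\sqrt{Q|\Omega|}}\ \widetilde F_a\big(w+[(t+cj,\,j)]\big).
\]
For fixed $c$ and $j$, the point $z=w+[(t+cj,j)]$ runs exactly once over the points of $\Omega'$ with $z_2\equiv j\pmod W$. Hence
\[
\|\Phi(j)\|^2=\E_a\ \frac W{|\Omega|}\sum_{z:\ z_2\equiv j\ (\mathrm{mod}\ W)}\|\widetilde F_a(z)\|^2\le1,
\]
where the inequality is Jensen's. In the notation of Lemma~\ref{lem:periodic}, \eqref{eq:mass} now reads $\E\|\Phi(j)\|^2\ge4/5$.

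It remains to bound $\Delta$. Fix $a,w,t,c,j,s,\ell$ and a unit $u$, and let $z=w+[(t+cj,j)]$. Let $b$ be any direction in the support of $\DD_3$ with $b\equiv(cu,u)\pmod W$. For $0\le h<\ell$, the points
\[
z+hsb\qquad\text{and}\qquad w+\big[(t+c(j+hsu),\ j+hsu)\big]
\]
differ by a vector $v$ to which \eqref{eq:almost} applies. Summing over $h$ gives
\[
\Big\|\sqrt{Q|\Omega|}\,\sum_{h=0}^{\ell-1}\Phi_{a,w,t,c}(j+hsu)-\sum_{h=0}^{\ell-1}\widetilde F_a(z+hsb)\Big\|\lesssim L^{-2}.
\]
When $c$ and $u$ are uniform, $(cu,u)$ has the same law as $b$ modulo $W$ under $\DD_3$. For fixed $c$, as $w$, $t$, and the multiple $j$ of $s$ vary, $z$ runs exactly once over $\Lambda_s\cap\Omega'$. So we may square the last estimate and average, to obtain
\[
\Delta\le2\,\E_{a,s,\ell}\ \E_{b\sim\DD_3}\ \frac s{|\Omega|}\sum_{z\in\Lambda_s}\Big\|\sum_{h=0}^{\ell-1}\widetilde F_a(z+hsb)\Big\|^2+O(L^{-4})\le49D^2 .
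\]

Lemma~\ref{lem:periodic} now gives $4/5\le1/100+49C/C_1$. This is false when $C_1$ is large. Hence \eqref{eq:assume} fails, and the theorem follows.
\end{proof}

The loss of $(\log\log N)^3$ in our bound on $D^2$ has two sources. One factor comes from the Kakeya set, whose gain $(3/2)^\omega$ is only $N^{\Theta(1/\log\log N)}$. The other two come from \eqref{eq:W}.

We expect that $\disc(\HH_N)=(\log N)^{1+o(1)}$. By the vector upper bound in Theorem~\ref{thm:main}, no argument that applies to all vector colorings can prove this. A proof would have to use that the colors are scalars.

\begin{thebibliography}{99}
\bibitem{BG} I. B\'ar\'any and V. S. Grinberg. On some combinatorial questions in finite-dimensional spaces. \emph{Linear Algebra Appl.} 41 (1981), 1--9.
\bibitem{Beck} J. Beck. Roth's estimate of the discrepancy of integer sequences is nearly sharp. \emph{Combinatorica} 1 (1981), 319--325.
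\bibitem{Bloom} T. F. Bloom. Erd\H{o}s problem \#67. \texttt{erdosproblems.com/67}.
\bibitem{BCC} P. Borwein, S. K. K. Choi, and M. Coons. Completely multiplicative functions taking values in $\{-1,1\}$. \emph{Trans. Amer. Math. Soc.} 362 (2010), 6279--6291.
\bibitem{Erdos} P. Erd\H{o}s. Some unsolved problems. \emph{Michigan Math. J.} 4 (1957), 291--300.
\bibitem{FXZ} J. Fox, M. W. Xu, and Y. Zhou. Discrepancy of arithmetic progressions in grids. \emph{Mathematika} 70 (2024).
\bibitem{FI} J. Friedlander and H. Iwaniec. \emph{Opera de Cribro}. American Mathematical Society, 2010.
\bibitem{Gallagher} P. X. Gallagher. A large sieve density estimate near $\sigma=1$. \emph{Invent. Math.} 11 (1970), 329--339.
\bibitem{GR} B. Green and I. Z. Ruzsa. On the arithmetic Kakeya conjecture of Katz and Tao. \emph{Period. Math. Hungar.} 78 (2019), 135--151.
\bibitem{HR} H. A. Helfgott and M. Radziwi\l\l. Expansion, divisibility and parity. arXiv:2103.06853.
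\bibitem{Krivine} J.-L. Krivine. Constantes de Grothendieck et fonctions de type positif sur les sph\`eres. \emph{Adv. Math.} 31 (1979), 16--30.
\bibitem{LN} L. Li and A. Nikolov. Discrepancy of arithmetic progressions in boxes and convex bodies. arXiv preprint, 2025.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l. Multiplicative functions in short intervals. \emph{Ann. of Math.} 183 (2016), 1015--1056.
\bibitem{MSh} K. Matom\"aki and X. Shao. Discorrelation between primes in short intervals and polynomial phases. \emph{Int. Math. Res. Not.} (2021). arXiv:1902.04708.
\bibitem{MS} J. Matou\v{s}ek and J. Spencer. Discrepancy in arithmetic progressions. \emph{J. Amer. Math. Soc.} 9 (1996), 195--204.
\bibitem{McNamara} R. McNamara. \emph{Dynamical methods for the Sarnak and Chowla conjectures}. PhD thesis, UCLA, 2021.
\bibitem{PPS} A. Perelli, J. Pintz, and S. Salerno. Bombieri's theorem in short intervals. \emph{Ann. Scuola Norm. Sup. Pisa} 11 (1984), 529--539.
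\bibitem{Pilatte} C. Pilatte. Improved bounds for the two-point logarithmic Chowla conjecture. arXiv:2310.19357.
\bibitem{Polymath} D. H. J. Polymath. The Erd\H{o}s discrepancy problem (Polymath5). Project wiki, 2010.
\bibitem{Roth} K. F. Roth. Remark concerning integer sequences. \emph{Acta Arith.} 9 (1964), 257--260.
\bibitem{Tao} T. Tao. The Erd\H{o}s discrepancy problem. \emph{Discrete Analysis} 2016:1.
\bibitem{TaoElliott} T. Tao. The logarithmically averaged Chowla and Elliott conjectures for two-point correlations. \emph{Forum Math. Pi} 4 (2016), e8.
\bibitem{Valko} B. Valk\'o. Discrepancy of arithmetic progressions in higher dimensions. \emph{J. Number Theory} 92 (2002), 117--130.
\bibitem{Zhan} T. Zhan. On the representation of large odd integer as a sum of three almost equal primes. \emph{Acta Math. Sinica (N.S.)} 7 (1991), 259--272.
\end{thebibliography}

\end{document}
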